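# Robust Principal Component Analysis without Incoherence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a low-rank matrix when a constant fraction of its entries is grossly corrupted. The standard guarantees for this problem require the matrix to be incoherent. We show that this requirement can be dropped. A sequence of Principal Component Pursuit problems, reweighted between solves, recovers *every* rational $n\times n$ matrix of rank $r$ exactly outside $O(r\sqrt n)$ rows and columns, in polynomial time. The errors occur at random positions, at any fixed rate below $1/2$, and an adversary chooses their values. Under the planted biclique conjecture, the order $r\sqrt n$ is optimal for efficient algorithms. The whole matrix is recovered if the error values are fixed in advance and every nonzero vector in the row and column spaces has at least $Cr\sqrt n\log n$ nonzero entries. This covers every matrix in general position of rank up to $c\sqrt n/\log n$, whatever its coherence and condition number. The results allow missing entries and yield a compressive measurement scheme.

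## 1 Introduction

Many data matrices are well described as a sum $M=L_0+S_0$ of a low-rank term and a sparse term whose entries may be very large. Robust Principal Component Analysis (RPCA) asks to separate the two. Its central tool is the convex program
$$\text{minimize}\quad \|L\|_*+\lambda\|S\|_1\quad\text{subject to}\quad L+S=M, \tag{1.1}$$
known as Principal Component Pursuit (PCP) [CLMW11, CSPW11]. PCP can correct a constant fraction of randomly located errors. Wright, Ganesh, Min and Ma [WGMM12] showed that it continues to work from a nearly minimal number of random linear measurements of $M$.

These theorems assume that $L_0$ is *incoherent*, meaning that its singular vectors are spread evenly over the coordinates. The usual justification is the matrix $e_1e_1^*$, which is both sparse and of low rank. That example shows that exactly sparse vectors in the row and column spaces can make the problem ambiguous. Incoherence excludes much more, since it forbids vectors that are only approximately sparse.

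### 1.1 Coherent RPCA

Multiplying the rows and columns of $M$ by positive numbers changes neither the rank of $L_0$ nor the support of $S_0$. It leaves the decomposition problem the same, but it can destroy incoherence.

Consider the rank-one matrix $(L_0)_{ij}=2^{-i-j}$. It has no zero entry, and majority votes on ratios of entries recover it from a small constant fraction of random errors. Yet every subgradient $G$ of the nuclear norm at $L_0$ has $G_{11}\ge 3/4-1/4$. So $(L_0,S_0)$ can solve (1.1) only if $\lambda\ge1/2$. The conditions $\|G\|\le1$ and $|G_{ij}|=\lambda$ on the support of $S_0$ then permit at most four errors in each row. Five errors in one row defeat PCP for every $\lambda$.

In this example a good rescaling is easy to guess. At higher rank it depends on the unknown row and column spaces, including directions whose singular values are exponentially small. Can one efficiently correct a constant fraction of errors in a matrix about which only the rank is known?

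### 1.2 Rescaled Pursuit

We show that one can, apart from a number of rows and columns that is optimal under a standard hardness conjecture. The algorithm learns the weights together with the matrix. It solves PCP on the weighted residual, halves the weights of rows and columns that appear too large, and then doubles the overall scale.

The analysis uses one inequality about the error pattern. That inequality does not involve $L_0$ and is unaffected by reweighting. From it we deduce that $T$ doublings require only $O(r\sqrt n\,T)$ halvings, including those that the algorithm ought to have made and did not. All but $O(r\sqrt n)$ rows and columns therefore keep pace with the doubling, and on them the error decays exponentially.

Section 2 states the results, and Section 3 compares them with earlier work. Section 4 analyzes the algorithm under a deterministic hypothesis. Section 5 supplies the probabilistic estimates, and Sections 6 and 7 prove the two main theorems. The appendices treat the lower bound and finite precision.

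## 2 Models and Main Results

Let $L_0\in\mathbb R^{m\times n}$, with $m\le n$ and $n\ge2$. We observe $M=L_0+S_0$ on a set $\Gamma$ that contains each position independently with probability $p\ge(\log n)/n$. Ordinary RPCA is the case $p=1$. A second set $\Omega$, independent of $\Gamma$, contains each position independently with probability $\rho$. We consider three models for the errors.

* **(A) Arbitrary values.** Here $\rho<1/2$, and $S_0$ is any matrix that vanishes off $\Omega$. It may depend on $L_0$, $\Gamma$ and $\Omega$. Put $\gamma=1-2\rho$.
* **(B) Random signs.** Here $\rho<1$, and $S_0$ has support $\Omega$, independent uniform signs and arbitrary magnitudes. Put $\gamma=1-\rho$. This is the error model of [WGMM12].
* **(C) Fixed values.** This is the special case of (A) in which $S_0$ agrees on $\Omega$ with a fixed matrix that has no zero entry. By conditioning, it includes random nonzero values that are independent of $(\Gamma,\Omega)$.

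The limit $1/2$ in (A) and (C) is necessary. At $\rho=1/2$, the all-ones and all-twos matrices can produce identically distributed data.

A *line* is a row or a column. A matrix is *$b$-bit* if its entries are fractions whose numerators and denominators are at most $2^b$ in magnitude. The observations are rational, and the algorithms are given the numerical parameters in the statements. Polynomial time means polynomial in $n$, $b$ and the bit length of the input.

**Theorem 2.1 (Recovery of Arbitrary Matrices).** *Let $L_0$ be any matrix of rank at most $r$, where $1\le r\le n$. Let the errors follow model (A) or (B), and put*
$$k=\frac{C_1\,r}{\gamma}\sqrt{\frac np}. \tag{2.1}$$
*There is a randomized polynomial-time algorithm with the following guarantees, each valid with probability at least $1-Cn^{-10}$.*

*(a) If $L_0$ is $b$-bit, the output equals $L_0$ outside at most $k$ lines.*

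*(b) Suppose that $L_0$ is real with $\|L_0\|\le B$. Suppose also that the observations contain further noise $N_0$ with $\sum_\Gamma|(N_0)_{ij}|\le\varepsilon$, where $0<\varepsilon\le B$. Then, outside at most $k\log(nB/\varepsilon)$ lines, the output differs from $L_0$ by at most $C\varepsilon/(\gamma p)$ in entrywise $\ell^1$ norm.*

For example, let $m=n$ and $p=1$, and let an adversary control a random 49% of the entries. Then every rational matrix of rank at most $c\sqrt n$ is recovered on 99% of its rows and columns. The theorem does not identify the exceptional lines.

To recover everything, we must exclude matrices like $e_1e_1^*$. The *distance* of a subspace is the smallest number of nonzero entries in a nonzero vector of it. Let $d(L_0)$ be the smaller of the distances of the row and column spaces of $L_0$. This quantity does not depend on the singular values or on any rescaling of lines.

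**Theorem 2.2 (Exact Recovery).** *Let $L_0$ be a $b$-bit matrix of rank $r\ge1$, let the errors follow model (C), and suppose that*
$$d(L_0)\ \ge\ \frac{C_2\,r}{\gamma^2}\sqrt{\frac np}\,\log n. \tag{2.2}$$
*Then a randomized polynomial-time algorithm returns $L_0$ exactly, with probability at least $1-Cn^{-10}$.*

An $n\times n$ matrix of rank $r$ is *in general position* if any $r$ of its rows are independent, and so are any $r$ of its columns. Then $d(L_0)=n-r+1$. For $p=1$ and fixed $\rho<1/2$, Theorem 2.2 covers every such matrix with $r\le c\sqrt n/\log n$. It also gives a compressive scheme that recovers both terms.

**Corollary 2.3 (Compressive Recovery).** *Let $L_0$ be a $b$-bit $n\times n$ matrix in general position, of rank $1\le r\le c\sqrt n/\log n$. Let $S_0$ follow model (C) with $\rho\le1/3$. With probability at least $1-Cn^{-10}$, the pair $(L_0,S_0)$ can be recovered in polynomial time from*
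$$C\,(\rho n^2+nr^2\log^2n)$$
*nonadaptive linear measurements of $M$. Their distribution depends only on $n$, $r$ and $\rho$.*

When $\rho n\ge r^2\log^2 n$, this is within a constant factor of the number of degrees of freedom.

The factor $\sqrt n$ in (2.1) has a computational explanation. The *planted biclique problem* concerns an $N\times N$ matrix of independent fair bits. The task is to decide whether a uniformly random $h\times h$ submatrix has been overwritten with ones. It is conjectured that no polynomial-time test has constant advantage when $h=o(\sqrt N)$; see [FGR+17] for evidence.

**Proposition 2.4 (Lower Bound).** *Let $h\ge40\log_2n$ and $rh\le n/2$. Suppose that a polynomial-time algorithm has the following property for every $n\times n$ zero-one matrix $L_0$ of rank $r$. Given $L_0$ with each entry flipped independently with probability $1/3$, it recovers $L_0$ outside $rh/40$ lines with probability at least $9/10$. Then, for large $n$, the planted biclique problem with $N=n-(r-1)h$ has a polynomial-time test with advantage at least $1/2$.*

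Under the conjecture, the bound $O(r\sqrt n)$ in Theorem 2.1 therefore cannot be improved to $o(r\sqrt n)$ for any $r\le\sqrt n$. The hard instances have distance $h$. So for $r=p=1$ and $\rho=1/3$, condition (2.2) is optimal up to the logarithm. We do not know whether its factor $r$ is necessary.

**Notation.** We write $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_*$ and $\|\cdot\|_1$ for the operator, Frobenius, nuclear and entrywise $\ell^1$ norms, and $\sigma_j$ for the $j$-th largest singular value. The operator $\mathcal P_\Gamma$ sets entries off $\Gamma$ to zero. The submatrix of $A$ on rows $I$ and columns $J$ is $A_{IJ}$, padded with zeros when convenient. The letters $C,c$, with or without subscripts, denote positive numerical constants.

A *discount* $w$ assigns a nonnegative integer $w_i$ to each row $i$ and $w_j$ to each column $j$. We write $|w|$ for the sum of all these integers, and put
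$$A[w]_{ij}=2^{-w_i-w_j}A_{ij}.$$
Discounting preserves rank and increases none of the four norms.

## 3 Relationship to the Literature

For square matrices, the theorem of [CLMW11] allows rank $cn/(\mu\log^2n)$. Here $\mu$ controls both the leverage scores of $L_0$ and the entries of the product $UV^*$ of its singular vector matrices. Later work treats dense errors [GWL+10], missing entries [CJSC13, Li13], compressive measurements [WGMM12, TV23] and nonconvex algorithms [NNS+14]. All of it assumes incoherence.

If only the leverage scores are controlled, the bound of [CLMW11] becomes $r\le c\sqrt n/(\mu\log n)$. Chen [Che15] showed that a barrier near $\sqrt n$ then follows from the hardness of planted clique. Proposition 2.4 adapts his reduction to partial recovery. Theorem 2.2 reaches the same rank $\sqrt n/\log n$ for matrices in general position, with no bound on $\mu$.

Our results do not contain the classical ones. Those allow much larger ranks when $UV^*$ is flat, and they cover some incoherent matrices of small distance. Corollary 2.3 uses designed measurements, whereas [WGMM12] uses a uniformly random subspace, and its dependence on $r$ is worse. Theorem 2.2 uses exact arithmetic and the value of $\rho$, and we do not claim that it is stable under dense noise. Our constants are far from practical.

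For coherent RPCA, Liu and Li [LL14] assume a suitable dictionary. Wang, Zhang and Zhang [WZZ14] propose lowering coherence by weighting rows and columns, and apply this idea to RPCA. Approximation schemes for $\ell^0$ low-rank approximation [CFG+24] handle arbitrary matrices, but are polynomial only for fixed rank. We know of no earlier polynomial-time guarantee for arbitrary matrices of polynomially growing rank at a constant error rate.

Two works are especially close.

* Kelner, Li, Liu, Sidford and Tian [KLL+23] complete an arbitrary low-rank matrix on 99% of its rows and columns from random entries. Their noise is bounded in Frobenius norm, so gross errors are not covered. The form of Theorem 2.1 follows theirs. So does the outline of Section 7: discard lines with many visible errors, find a reliable submatrix, and regress on held-out data. Their full recovery theorem assumes quantitative regularity of the subspaces, while (2.2) is purely algebraic.
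* Diakonikolas, Park and Tzamos [DPT21] solve linear regression under errors of type (A). They combine Forster's rescaling [For02] with $\ell^1$ minimization. This is our problem when one factor of $L_0$ is known, so that the weights can be computed in advance. Lemma 5.2 is a fixed-design version of their result.

We also use Sinkhorn scaling [Sin64], filtering from robust statistics [DKK+16], and the strategy of rescaling when a basic procedure fails [Chu15]. Our use of the contraction principle for $\ell^1$ norms follows [Tal90]. The contribution here is to find the weights when both factors are unknown.

## 4 General Rescaled Pursuit

In this section $\Gamma$, $S_0$ and $N_0$ are deterministic, and $M=L_0+S_0+N_0$. The one-sided derivative of $\|\mathcal P_\Gamma[\cdot]\|_1$ at $S_0$ in the direction $H$ is
$$g(H)=\sum_{\Gamma,\ (S_0)_{ij}=0}|H_{ij}|+\sum_{\Gamma,\ (S_0)_{ij}\ne0}\operatorname{sign}(S_0)_{ij}H_{ij}.$$

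**Definition 4.1.** Let $\theta>0$ and $\beta\ge1$. The pair $(\Gamma,S_0)$ is *$(\theta,\beta)$-benign* if
$$g(H)\ \ge\ \theta\left(\|H\|_1/\beta-\|H\|_*\right)\qquad\text{for all }H\in\mathbb R^{m\times n}. \tag{4.1}$$

This property depends on $S_0$ only through its signs, so it survives every positive rescaling of lines.

The *ridge leverage* of a row $a_i^*$ of a matrix $A$ is $a_i^*(\mathrm{Id}+A^*A)^{-1}a_i$. For a column, apply the same definition to $A^*$. We also put
$$\Phi(A)=\log\det(\mathrm{Id}+A^*A),\qquad \operatorname{df}(A)=\sum_j\frac{\sigma_j(A)^2}{1+\sigma_j(A)^2}.$$
The ridge leverages of the rows sum to $\operatorname{df}(A)$, as do those of the columns.

For $Z\neq0$ with singular value decomposition $U\Sigma V^*$, define a probability distribution $\pi_Z$ on lines by
$$\pi_Z(\text{row }i)=\frac{(U\Sigma U^*)_{ii}}{2\|Z\|_*},\qquad \pi_Z(\text{column }j)=\frac{(V\Sigma V^*)_{jj}}{2\|Z\|_*}.$$

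**The algorithm.** It keeps an estimate $X$ and positive diagonal weight matrices $D_1,D_2$. For any matrix $A$, write $\tilde A=D_1AD_2$, always with the current weights. To *halve* a line is to divide its weight by two.

Set $\lambda=1/(4\theta)$ and $\kappa=2\cdot10^6\beta$. Start from $X=0$, $D_1=B^{-1}\mathrm{Id}$ and $D_2=\mathrm{Id}$. Perform $T$ rounds of the following steps.

1. **Solve.** Find a minimizer $Z$ of $\|Z\|_*+\lambda\|\mathcal P_\Gamma[\tilde M-\tilde X-Z]\|_1$.
2. **Filter.** If $\|Z\|_*>105r$, draw a line from $\pi_Z$, halve it, and return to Step 1.
3. **Update.** Replace $X$ by $X+D_1^{-1}ZD_2^{-1}$. In round $T$, output $X$ and stop.
4. **Balance.** While some line of $\tilde X$ has ridge leverage above $1/\kappa$, halve it.
5. **Truncate.** Change $X$ so that $\tilde X$ is replaced by a best approximation of rank at most $4r$. Then double $D_1$.

The analysis permits the following inaccuracies. Step 1 may miss the minimum by $1/2$. Step 2 may evaluate $\|Z\|_*$ with error $1$, and $\pi_Z$ with total variation error $1/80$. Step 5 may replace $A=\tilde X$ by any $A'$ with
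$$\operatorname{rank}A'\le4r,\qquad\|A-A'\|\le\sigma_{4r+1}(A)+\tfrac12,\qquad\Phi(A')\le\Phi(A)+1. \tag{4.2}$$

**Theorem 4.2 (Rescaled Pursuit).** *Suppose that $\operatorname{rank}L_0\le r$, $\|L_0\|\le B$, the pair $(\Gamma,S_0)$ is $(\theta,\beta)$-benign, and*
$$\|\mathcal P_\Gamma[N_0]\|_1\le\theta rB\,2^{-T}. \tag{4.3}$$
*With probability at least $1-e^{-20\beta T}$, the algorithm makes at most $C_0\beta rT$ halvings, and there is a discount $w$ such that its output satisfies*
$$|w|\le C_0\beta rT,\qquad\|(X-L_0)[w]\|_1\le1078\,\beta rB\,2^{-T}. \tag{4.4}$$

We need two lemmas. The first describes what PCP achieves with no assumption on its target.

**Lemma 4.3.** *Under the hypotheses of Theorem 4.2, consider any execution of Step 1. Put $R=\tilde L_0-\tilde X$ and $E=R-Z$.*

*(a) For every discount $w$, we have $\|E[w]\|_1\le\beta\,(5\|E[w]\|_*+4r)$.*

*(b) If $\|R_{IJ}\|_*\le20r$ and $\|Z\|_*\ge104r$, then $\pi_Z$ gives total mass at least $1/16$ to the rows outside $I$ and the columns outside $J$.*

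*Proof.* No entry ever has weight above $2^{T-1}/B$, so (4.3) gives $\lambda\|\mathcal P_\Gamma[\tilde N_0]\|_1\le r/8$. Hence $Z$ minimizes
$$f(Z')=\|Z'\|_*+\lambda\|\mathcal P_\Gamma[R+\tilde S_0-Z']\|_1$$
to within $1/2+r/4\le r$.

Let $H_{ij}=t_{ij}E_{ij}$ with all $t_{ij}\in[0,1]$. The function $\varphi(x)=|(\tilde S_0)_{ij}+xE_{ij}|$ is convex, so $\varphi(1)-\varphi(1-t_{ij})\ge t_{ij}\varphi'(0+)$. Summing over $\Gamma$ gives
$$\|\mathcal P_\Gamma[\tilde S_0+E]\|_1-\|\mathcal P_\Gamma[\tilde S_0+E-H]\|_1\ge g(H).$$
Together with $f(Z)\le f(Z+H)+r$ and (4.1), this yields
$$\tfrac14\left(\|H\|_1/\beta-\|H\|_*\right)\le\|Z+H\|_*-\|Z\|_*+r. \tag{4.5}$$
Part (a) follows by taking $H=E[w]$ and using the triangle inequality.

For (b), take $H=E_{IJ}$ and write $z=\|Z\|_*$. Then $\|H\|_*\le z+20r$ and $\|Z+H\|_*\le\|Z-Z_{IJ}\|_*+20r$. So (4.5) gives
$$\|Z-Z_{IJ}\|_*\ge\tfrac34z-26r\ge z/2.$$
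Let $x$ be the $\pi_Z$-mass of the rows outside $I$, and $y$ that of the columns outside $J$. Factor $Z=(U\Sigma^{1/2})(V\Sigma^{1/2})^*$ and use $\|FG^*\|_*\le\|F\|_F\|G\|_F$. The rows of $Z$ outside $I$ then have nuclear norm at most $z\sqrt{2x}$, and the columns outside $J$ have nuclear norm at most $z\sqrt{2y}$. Thus
$$z/2\le z\sqrt{2x}+z\sqrt{2y}\le2z\sqrt{x+y}.\qquad\square$$

The second lemma keeps the rank of the estimate from growing.

**Lemma 4.4.** *Suppose that every line of $A$ has ridge leverage at most $1/\kappa$. Suppose also that $A_{IJ}$ omits at most $s$ lines and equals $L-H$, where $\operatorname{rank}L\le r$. Then*
$$\operatorname{df}(A)\le r+\|H\|_F^2+s/\kappa.$$

*Proof.* Deleting rows decreases $A^*A$ in the semidefinite order. This can only increase the ridge leverages of the remaining rows, so $\operatorname{df}$ falls by at most $|I^c|/\kappa$. It can only decrease the ridge leverages of the columns, which are the diagonal entries of $\mathrm{Id}-(\mathrm{Id}+A^*A)^{-1}$. We may therefore repeat the argument for columns, and obtain $\operatorname{df}(A_{IJ})\ge\operatorname{df}(A)-s/\kappa$. Finally, $\sigma_{r+j}(A_{IJ})\le\sigma_j(H)$ gives $\operatorname{df}(A_{IJ})\le r+\|H\|_F^2$. $\square$

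***Proof of Theorem 4.2.*** Alongside the algorithm we maintain a discount $u$, which the algorithm does not know. At every execution of Step 1, the residual $R=\tilde L_0-\tilde X$ will satisfy
$$\operatorname{rank}R\le5r,\qquad\|R[u]\|\le4. \tag{4.6}$$
In particular, $\|R[u]\|_*\le20r$. Initially (4.6) holds with $u=0$.

**(i) Filtering.** Call a halving in Step 2 *successful* if $u$ is positive on the chosen line. In that case decrease this entry of $u$ by one, so that $R[u]$ is unchanged. Otherwise keep $u$ as it is. In both cases (4.6) persists.

Let $I,J$ consist of the lines on which $u=0$ just before the halving. Then $R_{IJ}$ is a submatrix of $R[u]$, and $\|Z\|_*\ge104r$. By Lemma 4.3(b), each halving in Step 2 is successful with conditional probability at least $1/16-1/80=1/20$.

**(ii) Updating.** On reaching Step 3 we have $\|Z\|_*\le106r$, and the new weighted residual is $E=R-Z$. Choose a discount $v$ that minimizes
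$$|v|+500\,\|E[v]\|_1. \tag{4.7}$$
A minimizer exists because the sublevel sets are finite. Since $\|E[u]\|_*\le126r$, Lemma 4.3(a) gives $\|E[u]\|_1\le634\beta r$. Comparing $v$ with $u$, we obtain
$$|v|\le|u|+317000\,\beta r. \tag{4.8}$$

Put $H=E[v]$, and consider a line of $H$ with $\ell^1$ norm $s$. Raising $v$ by one on this line changes (4.7) by $1-250s$, so $s\le1/250$. If $v$ is positive on the line, lowering it by one changes (4.7) by $500s-1$, so $s\ge1/500$.

The upper bound holds for every row and column, and hence $\|H\|\le1/250$ by Schur's test. Also $H=R[v]-Z[v]$ with $\operatorname{rank}R[v]\le5r$, so $\sigma_{5r+j}(H)\le\sigma_j(Z)$. It follows that $\|H\|_*\le5r/250+106r\le107r$. By Lemma 4.3(a) and the inequality $\|H\|_F^2\le\|H\|\|H\|_*$,
$$\|H\|\le\tfrac1{250},\qquad\|H\|_F^2\le\tfrac r2,\qquad\|H\|_1\le539\beta r. \tag{4.9}$$
The $\ell^1$ norms of all the lines sum to $2\|H\|_1$. The lower bound on $s$ therefore shows that $v$ is positive on at most $539000\,\beta r$ lines.

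**(iii) Balancing and truncating.** Step 4 only shrinks weights, so the bounds (4.9) remain true for $(\tilde L_0-\tilde X)[v]$. When the step ends, apply Lemma 4.4 to $\tilde X$, omitting the lines on which $v>0$. This gives
$$\operatorname{df}(\tilde X)\le r+\frac r2+\frac{539000\,\beta r}{\kappa}\le2r.$$
Each singular value of size at least one contributes at least $1/2$ to $\operatorname{df}$. Hence $\sigma_{4r+1}(\tilde X)<1$, and truncation changes $\tilde X$ by at most $3/2$ in operator norm.

After the doubling, the new residual has rank at most $5r$ and satisfies $\|R[v]\|\le2(1/250+3/2)\le4$. Setting $u=v$ restores (4.6) for the next round.

**(iv) Counting halvings.** By (4.8), $|u|$ increases by at most $K=317000\,\beta rT$ in total. So there are at most $K$ successful halvings. If Step 2 makes $N=\lceil40K\rceil$ halvings, then at most $N/40$ of these $N$ are successful. By (i), comparison with a binomial variable and Chernoff's bound, this has probability at most $e^{-N/160}\le e^{-20\beta T}$.

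For Step 4, follow the nonnegative quantity $\Phi(\tilde X)$, which starts at zero. Halving a line of ridge leverage $\ell$ multiplies $\det(\mathrm{Id}+\tilde X^*\tilde X)$ by $1-3\ell/4$. Thus no halving increases $\Phi$, and each halving in Step 4 decreases it by at least $3/(4\kappa)$.

The function $\log(1+x^2)$ is 1-Lipschitz, and $\sum_j|\sigma_j(A+Z)-\sigma_j(A)|\le\|Z\|_*$. So Step 3 adds at most $106r$ to $\Phi$. Step 5 adds at most $1+4r\log4\le7r$. The total increase is at most $113rT$, and Step 4 makes at most $151\kappa rT$ halvings in all.

**(v) Conclusion.** Let the discount $a$ record how often each line has been halved. At the time of output, entry $(i,j)$ has weight $B^{-1}2^{T-1}2^{-a_i-a_j}$. Take $w=a+v$, with $v$ from the last round. Outside the event excluded in (iv), we have $|w|\le C_0\beta rT$. The last bound in (4.9) is then exactly (4.4). $\square$

## 5 Key Probabilistic Lemmas

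We use three standard facts. Below, the $\xi_j$ are independent variables in $[-1,1]$, and the $\epsilon_j$ are independent uniform signs.

First, let $\mathcal K$ be a bounded set containing $0$, and let $\Psi$ be convex and nondecreasing. Symmetrization and the contraction principle [BLM13, Theorem 11.6] give
$$\mathbb E\,\Psi\Big(\sup_{z\in\mathcal K}\sum_j(\mathbb E\xi_j-\xi_j)|z_j|\Big)\le\mathbb E\,\Psi\Big(2\sup_{z\in\mathcal K}\sum_j\epsilon_j\xi_jz_j\Big). \tag{5.1}$$

Second, a convex 1-Lipschitz function of $(\xi_j)$ exceeds its mean by $t$ with probability at most $e^{-t^2/8}$ [BLM13, Theorem 6.10].

Third, the expected operator norm of a matrix with iid centered entries is at most a constant times the expected largest Euclidean norm of its lines [Seg00]. Suppose the entries lie in $\{0,\pm1\}$ and are nonzero with probability at most $p$, where $pn\ge\log n$. By Chernoff's bound, the expected operator norm is then at most $C\sqrt{pn}$.

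**Lemma 5.1.** *In models (A) and (B), with probability at least $1-2n^{-10}$, the pair $(\Gamma,S_0)$ is $(\theta,\beta)$-benign for $\theta=C\sqrt{pn}$ and $\beta=\theta/(\gamma p)$.*

*Proof.* In model (A), let $\xi_{ij}$ equal $1$ on $\Gamma\setminus\Omega$, $-1$ on $\Gamma\cap\Omega$, and $0$ elsewhere. Then $\mathbb E\xi_{ij}=\gamma p$, and for every admissible $S_0$,
$$g(H)\ge\sum_{ij}\xi_{ij}|H_{ij}|\ge\gamma p\|H\|_1-F\|H\|_*,\qquad F=\sup_{\|H\|_*\le1}\sum_{ij}(\gamma p-\xi_{ij})|H_{ij}|.$$
By (5.1), $\mathbb EF\le2\,\mathbb E\|(\epsilon_{ij}\xi_{ij})\|\le C\sqrt{pn}$. The function $F$ is convex in $\xi$, and it is 1-Lipschitz because $\|H\|_F\le\|H\|_*$. So $F\le C\sqrt{pn}$ with probability at least $1-n^{-10}$.

In model (B), let $\xi$ be the indicator of $\Gamma\setminus\Omega$. Again $\mathbb E\xi_{ij}=\gamma p$, and now
$$g(H)=\sum_{ij}\xi_{ij}|H_{ij}|+\langle\mathcal P_\Gamma[\operatorname{sign}S_0],H\rangle.$$
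The first term is treated as before. The second is at least $-\|\mathcal P_\Gamma[\operatorname{sign}S_0]\|\,\|H\|_*$. By the second and third facts, this operator norm is at most $C\sqrt{pn}$ with probability at least $1-n^{-10}$. $\square$

The next lemma decodes a single line once a subspace containing it is known.

**Lemma 5.2.** *Let $\mathcal V\subseteq\mathbb R^h$, $h\le n$, be a subspace of dimension $r$ and distance at least $d$, given by a rational basis. Suppose that each coordinate of a fixed rational vector $x\in\mathcal V$ is independently observed with probability $p$ and corrupted with probability $\rho<1/2$. Put $\gamma=1-2\rho$. Then $x$ can be recovered in polynomial time, except with probability $2n\exp(-p\gamma^2d/(64r))$.*

*Proof.* Let $V$ be an integer basis matrix, and put $\tau=4r/d$. For a positive diagonal matrix $D$, let $\Pi$ be the orthogonal projection onto $D\mathcal V$. Starting from $D=\mathrm{Id}$, halve $D_{jj}$ whenever $\Pi_{jj}>\tau$. Each halving multiplies $\det(V^*D^2V)$ by $1-3\Pi_{jj}/4\le e^{-3r/d}$.

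After $t$ halvings, fewer than $d$ coordinates have been halved more than $t/d$ times. The other rows of $V$ therefore have rank $r$. The Cauchy–Binet formula gives $\det(V^*D^2V)\ge4^{-rt/d}$. Hence the procedure stops after at most $(d/r)\log\det(V^*V)$ steps. At that point $|\Pi_{lj}|\le\tau$ and $\sum_j\Pi_{lj}^2\le\tau$ for all $l,j$.

Given the data $y$, minimize $\sum_{j\text{ observed}}D_{jj}|y_j-x'_j|$ over $x'\in\mathcal V$. This is a linear program. Define $\xi_j$ as for model (A) in Lemma 5.1. The unique minimizer is $x$ if $\sum_j\xi_j|z_j|>0$ for every nonzero $z\in D\mathcal V$. For this it suffices that
$$F=\sup\Big\{\sum_j(\gamma p-\xi_j)|z_j|:\ z\in D\mathcal V,\ \|z\|_1\le1\Big\}<\gamma p.$$
For such $z$ we have $z=\Pi z$, so $\sum_j\epsilon_j\xi_jz_j\le\max_l|\sum_j\Pi_{lj}\epsilon_j\xi_j|$. Take $s=\gamma/(8\tau)$, and use (5.1) together with $\cosh t\le1+t^2$ for $|t|\le1$. We obtain
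$$\mathbb Ee^{sF}\le2\sum_l\prod_j\big(1+p(\cosh(2s\Pi_{lj})-1)\big)\le2n\,e^{4ps^2\tau}.$$
Markov's inequality gives $\mathbb P[F\ge\gamma p]\le2n\,e^{-p\gamma^2/(16\tau)}$. $\square$

**Lemma 5.3.** *Let $\mathcal V\subseteq\mathbb R^h$, $h\le n$, have dimension $r$ and distance at least $d$. Keep each coordinate independently with probability at least $1/4$. Except with probability $n^re^{-d/32}$, every nonzero vector of $\mathcal V$ has at least $d/8$ nonzero entries among the kept coordinates.*

*Proof.* Consider the coordinate functionals on $\mathcal V$ that vanish at a given nonzero vector. They span a space of dimension less than $r$, and they include every coordinate functional in that span. So each zero set is determined by fewer than $r$ coordinates, and there are at most $n^r$ possible supports. Apply Chernoff's bound to each support and take a union bound. $\square$

## 6 Proof of Theorem 2.1: Recovery of Arbitrary Matrices

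Run the algorithm of Section 4 with the parameters of Lemma 5.1, taking $\theta\ge2$ rational. Since $\beta\ge\sqrt n$, that lemma and Theorem 4.2 together fail with probability at most $Cn^{-10}$. We stop the algorithm if it exceeds $C_0\beta rT$ halvings. Appendix B verifies that the running time is polynomial.

**(i) Exact observations.** We may assume $\beta r\le n$, since otherwise the claim is vacuous. Take $B=n2^b$, and choose $T=O(b+\log n)$ so that
$$1078\,\beta rB\,2^{-T/2}<2^{-2b-1}.$$
The discount in (4.4) exceeds $T/4$ on at most $4C_0\beta r\le k$ lines. Off these lines, $|X_{ij}-(L_0)_{ij}|<2^{-2b-1}$.

Distinct $b$-bit fractions differ by at least $2^{-2b}$. Replace each entry of $X$ by the $b$-bit fraction at distance less than $2^{-2b-1}$ from it, or by zero if there is none. Continued fractions do this in polynomial time. This proves (a).

**(ii) Dense noise.** Take $T=\lfloor\log_2(\theta rB/\varepsilon)\rfloor$. Then $1\le T\le C\log(nB/\varepsilon)$ and $\varepsilon\le\theta rB2^{-T}<2\varepsilon$, so (4.3) holds. The discount in (4.4) is nonzero on at most $C_0\beta rT$ lines. Off these lines the $\ell^1$ error is at most $2156\,\beta\varepsilon/\theta=2156\,\varepsilon/(\gamma p)$. This proves (b). $\square$

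## 7 Proof of Theorem 2.2: Upgrade to Exact Recovery

The difficulty is that the exceptional lines are unknown. A statistical test will remove enough lines that each remaining one has few wrong entries. The following algebraic lemma then removes the rest.

**Lemma 7.1.** *Let $Y$ and $L$ be rational matrices of the same size, with $\operatorname{rank}L=r$. Suppose that $E=Y-L$ vanishes outside $K$ lines and has at most $\Delta$ nonzero entries in each line. Put $\eta=\Delta+1$, and assume that $d(L)>2K+3\eta r$. Then every minimizer $(I,J)$ of*
$$|I^c|+|J^c|+\eta\operatorname{rank}Y_{IJ} \tag{7.1}$$
*satisfies $Y_{IJ}=L_{IJ}$ and $|I^c|+|J^c|\le K+\eta r$. A minimizer can be found in polynomial time.*

*Proof.* In the matrix $[\,\mathrm{Id}\mid Y\,]$, the columns indexed by $I^c\sqcup J$ have rank $|I^c|+\operatorname{rank}Y_{IJ}$. So (7.1) is a submodular function of $I^c\sqcup J$, and it can be minimized in polynomial time [GLS88]. Deleting the $K$ given lines shows that the minimum is at most $K+\eta r$.

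Suppose that $e=\operatorname{rank}E_{IJ}$ is positive. Since $e\le\operatorname{rank}Y_{IJ}+r$, we have $\eta e\le K+2\eta r$. Let $I_1$ and $J_1$ be the sets of nonzero rows and nonzero columns of $E_{IJ}$. Some $e$ rows span its row space, and their supports cover $J_1$. Hence $|J_1|\le\Delta e$, and likewise $|I_1|\le\Delta e$. Both $I^c\cup I_1$ and $J^c\cup J_1$ therefore have fewer than $d(L)$ elements.

Deleting fewer than $d(L)$ rows and fewer than $d(L)$ columns leaves both factors in a rank factorization of $L$ with full rank. So $Y_{I,J\setminus J_1}=L_{I,J\setminus J_1}$ has rank $r$, and its columns span the column space of $L_{IJ}$. It follows that the column space of $Y_{IJ}$ is the sum of those of $L_{IJ}$ and $E_{IJ}$.

This sum is direct. A vector in the intersection is the restriction of a vector in the column space of $L$ that is supported on $I^c\cup I_1$, and such a vector is zero. Thus $\operatorname{rank}Y_{IJ}=r+e$. Deleting $J_1$ now changes (7.1) by at most $\Delta e-\eta e<0$, a contradiction. $\square$

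***Proof of Theorem 2.2.*** Let $d$ be the right side of (2.2), rounded up, and let $\ell=\lceil\log_2n\rceil$. Since $d\le n$, we have $pn\ge C_2^2\log^2n$. By the *state* of a position we mean its membership in $\Gamma$ and in $\Omega$. In model (C), each observation depends only on the state of its own position.

**(i) Splitting the data.** The algorithm makes the following independent choices.

* Each row is *reserved* with probability $1/2$.
* Each unreserved row and each column receives a *label*. The label is $0$ with probability $1/2$, and is otherwise uniform on $\{1,\dots,\ell\}$.
* Each position in an unreserved row receives a uniform *color* in $\{1,2\}$.

Apply Lemma 5.3 to the column space of $L_0$ twice, with the reserved rows and with the rows of label $0$. Apply it also to the row space, with the columns of label $0$. With probability at least $1-3n^{-10}$, all three restrictions have dimension $r$ and distance at least $d/8$.

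Until paragraph (iv) we use only the unreserved rows. For each color $c$, apply Theorem 2.1(a) to the observations of that color, whose sampling rate is $p/2$. Call the output $Y^{(c)}$. Define $Y$ to equal $Y^{(2)}$ at positions of color $1$, and $Y^{(1)}$ at positions of color $2$.

Let $G_c$ be the bipartite graph on lines whose edges are the positions of color $c$ where $Y\ne L_0$. With probability at least $1-Cn^{-10}$, each $G_c$ has a vertex cover of size at most $k=C\gamma^{-1}r\sqrt{n/p}$.

**(ii) Reducing the degrees.** Fix a color $c$. Condition on the set of reserved rows, the colors, the states of the other color, and the coins used to compute $Y^{(3-c)}$. This fixes $G_c$. The labels and the states of color $c$ remain independent, with their original distributions. Define
$$F_{ij}=p^{-1}\big(\mathbf 1\{M_{ij}\ne Y_{ij}\}-\rho\big)$$
at observed positions of color $c$, and $F_{ij}=0$ elsewhere. These variables are independent, with $|F_{ij}|\le1/p$ and $\mathbb EF_{ij}^2\le1/p$. A correct prediction disagrees with $M$ with probability exactly $\rho$, and a wrong one with probability at least $1-\rho$. Hence $\mathbb EF_{ij}=0$ off $G_c$, and $\mathbb EF_{ij}\in[\gamma,1]$ on $G_c$.

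Put $\delta=\lceil C\gamma^{-1}\sqrt{n/p}\,\log n\rceil$ and $\delta_t=\max(n2^{-t},\delta)$. Initially all lines are *active*. In stage $t=1,\dots,\ell$, give each active row $i$ the score
$$s_i=(2\ell-t+1)\sum_{j\text{ active, of label }t}F_{ij},$$
and score the active columns in the same way. Then deactivate all lines of label $t$, and all lines whose score exceeds $\gamma\delta_t/2$.

Before stage $t$, the procedure has examined only which lines have each of the labels $1,\dots,t-1$, and the entries of $F$ on those lines. Given this history, the entries of $F$ between active lines still have their original distribution. The active lines have label $t$ independently, each with probability $1/(2\ell-t+1)$.

So $s_i$ is a sum of at most $n$ independent terms, each with magnitude and second moment at most $2\ell/p$. Its mean lies between $\gamma\deg(i)$ and $\deg(i)$, where degrees refer to the active part of $G_c$. By Bernstein's inequality, except with probability $n^{-12}$, the score is within
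$$C\Big(\sqrt{n\ell\log n/p}+\ell\log n/p\Big)\le\gamma\delta/4$$
of its mean. Here we used $pn\ge\log^2n$ and took the constant in $\delta$ large. Assume this estimate for all lines and all stages.

A line of degree above $\delta_t$ has score above $3\gamma\delta_t/4$ and is deactivated. Thus all degrees are at most $\delta_t$ after stage $t$. Before stage $t$, the vertex cover shows that the active graph has at most $k\delta_{t-1}\le2k\delta_t$ edges. A line deactivated because of its score has degree above $\gamma\delta_t/4$, so there are at most $16k/\gamma$ such lines in each stage. After the last stage, all degrees are at most $\delta_\ell=\delta$.

Run this procedure separately for the two colors, and keep the lines that survive both runs. These are the lines of label $0$, with at most $32k\ell/\gamma$ exceptions. On the surviving submatrix, $Y-L_0$ has at most $2\delta$ nonzero entries per line and vanishes outside $2k$ lines.

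**(iii) Finding a correct submatrix.** If $C_2$ is large enough, then
$$32k\ell/\gamma+4k+3(2\delta+1)r\le d/32.$$
By (i), the surviving submatrix of $L_0$ has rank $r$ and distance at least $3d/32$. Lemma 7.1 applies to it with $K=2k$ and $\Delta=2\delta$. We obtain known sets $I,J$ with $Y_{IJ}=(L_0)_{IJ}$. This submatrix has rank $r$ and distance at least $d/16$. Its row space is therefore the restriction to $J$ of the row space of $L_0$.

**(iv) Decoding the rest.** Apply Lemma 5.2 in three passes.

1. Decode each reserved row on the columns $J$, using the subspace found in (iii). That subspace was computed without the states of the reserved rows, so the lemma applies conditionally. The decoded block has rank $r$. It reveals the column space of $L_0$ restricted to the reserved rows.
2. Use this subspace to decode every column on the reserved rows. This reveals the full row space of $L_0$.
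3. Use the row space to decode every remaining row.

Given the set of reserved rows, the subspaces in passes 2 and 3 are deterministic. The decoder of Lemma 5.2 depends only on the subspace, and not on its basis. So reusing the data in these passes causes no difficulty.

All three subspaces have distance at least $d/16$. Moreover, $p\gamma^2d/r\ge C_2\sqrt{pn}\log n\ge C_2\log n$. Each decoding therefore fails with probability at most $n^{-12}$.

**(v) Probability.** Summing the failure probabilities in (i), (ii) and (iv) gives at most $Cn^{-10}$. Every step takes polynomial time. $\square$

***Proof of Corollary 2.3.*** Observe each entry with a rational probability $p$ of order $Cr^2\log^2n/n$. For large $C$ and small $c$, we have $p\le1$ and (2.2) holds. Theorem 2.2 then recovers $L_0$.

Also put $s=\lceil2\rho n^2+n\rceil$, number the positions $e=1,\dots,n^2$, and measure the power sums $\sum_e e^tM_e$ for $0\le t<2s$. Except with probability $2e^{-cn}$, we have $\|S_0\|_0\le s$ and $|\Gamma|\le2pn^2$. Subtracting the contribution of $L_0$ leaves $2s$ power sums of an $s$-sparse vector. Prony's method, in exact rational arithmetic, recovers $S_0$ from them in polynomial time. $\square$

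## A Proof of Proposition 2.4: Lower Bound

Given an $N\times N$ instance, add $(r-1)h$ new rows and as many new columns. On the new lines, plant $r-1$ all-ones blocks of size $h\times h$, no two sharing a line. Fill the other new positions with fair bits, and permute the rows and columns at random. Finally, replace each one by a zero independently with probability $1/3$.

Suppose that the instance contains a planted block. Let $L_0$ be the indicator of all $r$ blocks, a matrix of rank $r$ and distance $h$. The constructed matrix is $L_0$ with each entry flipped independently with probability $1/3$. Given $L_0$ and the constructed matrix, the original block is uniformly distributed among the $r$ blocks. Run the assumed algorithm, and condition on its output $Y$ being correct outside at most $k=rh/40$ exceptional lines.

While some remaining line of $Y$ has more than $2h$ nonzero entries, choose one of these entries uniformly and delete its row and column. Each line of $L_0$ has at most $h$ nonzero entries. So each step deletes an exceptional line with probability at least $1/2$, and the expected number of steps is at most $2k$.

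The expected number of lines that are exceptional or deleted is thus at most $5k=rh/8$. By symmetry and Markov's inequality, with probability at least $3/4$ at most $h/2$ of them belong to the original block. Then some remaining row of $Y$ has at most $2h$ nonzero entries, of which at least $h/2$ lie in columns of the original block.

Put $s=\lceil3\log_2n\rceil\le h/10$. A random $s$-subset of the support of that row consists of such columns with probability at least $5^{-s}\ge n^{-7}/5$. For each remaining row with at least $s$ nonzero entries, draw $n^8$ random $s$-subsets of its support. Accept if one of them consists of original columns on which $s$ rows of the original instance are all ones.

In the planted case, this test accepts with probability at least $\frac9{10}\cdot\frac34-o(1)$. In the unplanted case, it accepts with probability at most $n^{2s}2^{-s^2}=o(1)$. $\square$

## B Finite Precision

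The number of halvings is at most $C_0\beta rT$. So all weights have polynomial bit length, and Step 1 is executed polynomially often.

Step 1 minimizes a Lipschitz convex function. Its minimizers lie in the Frobenius ball whose radius is the objective value at zero. The ellipsoid method therefore finds a rational $1/2$-approximate minimizer in polynomial time [GLS88]. The quantities in Step 2 can be computed to the stated accuracy from approximate square roots of $ZZ^*$ and $Z^*Z$. Ridge leverages are rational and are computed exactly.

In Step 5, the bound $\Phi(\tilde X)\le113rT$ gives $\|\tilde X\|\le e^{57rT}$. Compute a singular value decomposition of a matrix within $1/8$ of $\tilde X$ in nuclear norm, and truncate it to rank $4r$. Round the two factors of the result to $O(rT+\log n)$ binary digits, so that their product moves by at most $1/8$ in nuclear norm. The product satisfies (4.2). This rounding resets the bit length of the estimate in every round, so all numbers remain of polynomial length. $\square$
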